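# Algorithmic Pricing via Discounted Virtual Prices

Claude

*Autonomous unpublished manuscript*

**Abstract**

In *Bayesian unit-demand pricing*, a seller posts prices on $n$ items for a consumer who wants one of them and whose values are independent. Chawla, Hartline and Kleinberg (2007) showed that a uniform virtual price earns a third of the revenue of Myerson's auction for the same distributions, and is therefore a 3-approximation to the optimal pricing. The factor was lowered to 2 in 2010, and 2 is tight for uniform virtual prices. The problem was recently shown to have a polynomial-time approximation scheme.

We improve both the structural and the algorithmic guarantee. Our main result is that a uniform virtual price, followed by a five percent discount on each item's markup, is a $9/5$-approximation to Myerson's auction. No regularity assumption is needed. We then give a $(1-\epsilon)$-approximation to the optimal pricing that runs in time $2^{\mathrm{poly}(1/\epsilon)}$ times a fixed polynomial in the input size, and show that there is no fully polynomial scheme unless P = NP. We also lower the best bound on the gap between lotteries and item pricings from 3 to $1+\pi^2/6<2.65$.

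## 1 Introduction

A seller of substitutes competes with herself, since every cheap item on the menu can draw a consumer away from an expensive one. Optimal prices are therefore hard to describe and to compute, even in the following basic model.

**Definition 1 (Bayesian Unit-demand Pricing Problem (BUPP))**
*Given,*
- *$n$ items and one unit-demand consumer, and*
- *independent distributions $F_1,\dots,F_n$ for her values $v_1,\dots,v_n$.*

*Goal: find item prices that maximize expected revenue.*

Chawla, Hartline and Kleinberg (2007) compared BUPP with the auction of a single item to $n$ bidders with values $v_1,\dots,v_n$. The optimal auction of Myerson (1981) earns at least as much as any pricing, and they recovered a third of its revenue by giving all items the same *virtual price*. Their theorem has since been strengthened in three directions.

The first keeps the auction as the benchmark. Chawla, Hartline, Malec and Sivan (2010) obtained the factor 2 from the prophet inequality. Their analysis lets an adversary decide which acceptable item is bought, and in that model 2 is optimal. Jin and Lu (2024) showed that 2 is also tight for uniform virtual prices against the optimal pricing.

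The second allows the seller to offer lotteries. Chawla, Malec and Sivan (2015) showed that item pricing is a 4-approximation to the optimal lottery menu; see also Cai, Devanur and Weinberg (2021). Jin and Lu improved this to 3.

The third is computational. Chen et al. (2014) proved that BUPP is NP-hard. Cai and Daskalakis (2015) gave an additive approximation scheme for values in $[0,1]$, and asked whether its running time can be made polynomial in $n$ and $1/\epsilon$. Bowers, Garbea, Pountourakis and Taggart (2025) gave a multiplicative scheme for all discrete distributions. The degree of their polynomial grows with $1/\epsilon$.

To our knowledge these are the best results to date. We improve on each of them:

- A discounted uniform virtual price is a $9/5$-approximation to the optimal auction (Theorem 8).
- The better of a uniform price and a uniform virtual price is a $(1+\pi^2/6)$-approximation to the optimal lottery menu (Theorem 10).
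- For discrete distributions, a $(1-\epsilon)$-approximation to the optimal pricing can be computed in time $2^{O(\epsilon^{-9}\log(1/\epsilon))}$ times a fixed polynomial in the input size (Theorem 14).
- BUPP is strongly NP-hard and, unless P = NP, has no fully polynomial scheme (Theorem 17). The question of Cai and Daskalakis therefore has a negative answer.

An example shows why a discount helps. Let item 1 have a value uniform on $[1,1+\gamma]$, and let item 2 be worth $1/\gamma$ with probability $\gamma$ and nothing otherwise. An auction earns at least $2-\gamma$. A uniform virtual price charges $1/\gamma$ for item 2 and leaves the consumer no utility from it. She takes item 1 whenever it is acceptable, and the revenue is at most $1+\gamma$. For small $\gamma$, a slight discount on item 2 reverses her preference.

In general, a cheap item can defeat the discount only if its value has a heavy upper tail, and the optimality of its reserve price limits that tail. Section 3 turns this observation into the factor $9/5$. Section 4 treats lotteries. Sections 5 and 6 give the approximation scheme and the hardness result.

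## 2 Notation and preliminaries

Values are independent, nonnegative and less than some constant $H$. The distributions may have atoms and need not be regular. We write $q_i(\tau)=\Pr[v_i\ge\tau]$.

Given prices $\mathbf p$, an item is *acceptable* if $v_i\ge p_i$. The consumer buys an acceptable item of greatest utility $v_i-p_i$, if there is one. As is standard, ties go to the most expensive item. We write $\mathcal R^{\mathbf p}$ for the expected revenue, $\mathrm{OPT}=\sup_{\mathbf p}\mathcal R^{\mathbf p}$, and $\mathcal R^{\mathcal M}$ for the revenue of the optimal single-item auction. The probability that no item is acceptable is $\chi(\mathbf p)=\prod_i(1-q_i(p_i))$.

**Reserves and the optimal auction**

**Definition 2** *For $\nu\in[0,H]$, let*
$$S_i(\nu)=\max_{\nu\le\tau\le H}(\tau-\nu)\,q_i(\tau),\qquad S(\nu)=\sum_i S_i(\nu).$$
*A maximizer $\tau$ is a $\nu$-reserve for item $i$. A vector $\boldsymbol\tau$ of $\nu$-reserves, one for each item, has uniform virtual price $\nu$.*

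The maximum is attained because $q_i$ is upper semicontinuous. The function $S_i$ is non-increasing and 1-Lipschitz. For a regular distribution, a $\nu$-reserve is an inverse virtual valuation of $\nu$. The definition immediately gives a tail bound.

**Fact 1** *For $z>0$, $\Pr[v_i-\nu\ge z]\le S_i(\nu)/z$.*

The next two statements are standard consequences of Myerson's theory.

**Lemma 2** *For $c\in[0,H]$ and non-decreasing $y:[0,\infty)\to[0,1]$,*
$$\mathbf E\Big[\mathbf 1\{v_i>c\}\Big((v_i-c)\,y(v_i)-\int_c^{v_i}y(t)\,dt\Big)\Big]\le S_i(c).$$

*Proof:* The left side is linear in $y$, and $y$ is an average of indicators of (possibly empty) upper half-lines. For a half-line with endpoint $\tau$, the expression inside the expectation is at most $(\tau-c)^+\mathbf 1\{v_i\ge\tau\}$. □

**Corollary 3** *For every $\nu\in[0,H]$, both $\mathcal R^{\mathcal M}$ and $\mathrm{OPT}$ are at most $\nu+S(\nu)$.*

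*Proof:* In an incentive-compatible, individually rational auction, bidder $i$ wins with a non-decreasing interim probability $y_i(v_i)$ and pays at most $v_iy_i(v_i)-\int_0^{v_i}y_i$. By Lemma 2 her expected payment is at most $\nu\,\mathbf E[y_i(v_i)]+S_i(\nu)$. Now use $\sum_i\mathbf E[y_i(v_i)]\le1$. For a pricing, $\mathcal R^{\mathbf p}\le\nu+\sum_i(p_i-\nu)^+q_i(p_i)\le \nu+S(\nu)$. □

The quantity $\min_\nu(\nu+S(\nu))$ is the dual form of the *ex ante relaxation* (Alaei, 2014).

**The computational model**

All running times refer to the *discrete explicit* model, in which each $F_i$ is a list of rational values and probabilities. There $S_i$ is the upper envelope of polynomially many lines, so its breakpoints can be computed in polynomial time. So can $\mathcal R^{\mathbf p}$ for a given $\mathbf p$.

## 3 Approximating the optimal auction

Fix $\eta=1/20$.

**Definition 3 (Discounted pricing)** *Let $\boldsymbol\tau$ be a vector of $\nu$-reserves. The* margin *of item $i$ is $s_i=\tau_i-\nu$. The* discounted pricing *is $p_i=\nu+(1-\eta)s_i$.*

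In the analysis we allow $\boldsymbol\tau$ to be *mixed*: each $\tau_i$ is drawn from finitely many $\nu$-reserves, independently of everything else. Then $\chi(\boldsymbol\tau)$ and $\mathcal R^{\mathbf p}$ are averaged over these draws.

We first bound the payment in terms of the margin of one item (Lemma 4). We then bound that margin by comparing items two at a time (Lemmas 5 and 6), and finally choose $\nu$ (Lemma 7).

### 3.1 The leader

Call item $i$ *active* if $v_i\ge\tau_i$. Its utility at the discounted price is $u_i=v_i-\nu-(1-\eta)s_i$, so it is active exactly when $u_i\ge\eta s_i$. Give each item an independent uniform label $\xi_i\in[0,1]$, and rank the active items lexicographically by $(u_i,\xi_i)$. The highest-ranked one is the *leader*. Let $s^*$ be its margin, with $s^*=0$ if no item is active.

**Lemma 4** *The discounted pricing satisfies $\mathcal R^{\mathbf p}\ge(1-\chi(\boldsymbol\tau))\,\nu+(1-\eta)\,\mathbf E[s^*]$.*

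*Proof:* It suffices to show that the consumer pays at least $p_i$ when $i$ is the leader. Since $u_i\ge0$, she buys some item $j$ with $u_j\ge u_i$. If $j$ is active, then $u_j=u_i$ and the tie-breaking rule gives $p_j\ge p_i$. Otherwise $\eta s_j>u_j\ge u_i\ge\eta s_i$, so $p_j>p_i$. □

### 3.2 Comparing items in pairs

For $0\le m\le M$ define
$$\ell(m,M)=m+(M-m)\,\frac{m}{(1-\eta)m+\eta M},\qquad \ell(0,0)=0.$$
This will bound the expected margin of the loser when two active items with margins $m$ and $M$ are compared. Without a discount it would equal $M$ for all $m>0$, and the constant in the next lemma would be 2.

**Lemma 5** *If $s,s'$ are i.i.d., nonnegative and finitely supported, then*
$$\mathbf E\big[\ell(\min(s,s'),\max(s,s'))\big]\le1.32\,\mathbf E[s].$$

*Proof:* For $A,B\ge0$, not both zero, the minimum of $(1-\delta)^2A+\delta^2B$ over real $\delta$ is $AB/(A+B)$. Taking $A=M-m$ and $B=m/\eta$ gives, for every $\delta$,
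$$\ell(m,M)\le m+(1-\delta)^2(M-m)+20\,\delta^2m.\tag{1}$$

Write $s=\sigma(w)$ and $s'=\sigma(w')$, where $\sigma$ is non-increasing and $w,w'$ are independent and uniform on $(0,1)$. Apply (1) with
$$M=\sigma(\min(w,w')),\qquad m=\sigma(\max(w,w')),\qquad\delta=\tfrac38\big|\sqrt w-\sqrt{w'}\big|.$$
The right side of (1) is now linear in $\sigma$. Up to a null set, $\sigma$ is a nonnegative combination of the functions $\mathbf 1\{w<z^2\}$ with $0<z\le1$. So it suffices to show that, for each of these functions, the right side has expectation at most $1.32z^2$.

Pairs with both $w$ and $w'$ below $z^2$ contribute
$$\int_0^{z^2}\!\!\int_0^{z^2}(1+20\delta^2)\,dw'\,dw=z^4+\tfrac5{16}z^6.$$
Pairs with exactly one of them below $z^2$ contribute
$$2\int_{z^2}^1\!\int_0^{z^2}(1-\delta)^2\,dw'\,dw=z^2\Big[2(1-z^2)-(1-z)+\tfrac9{64}\big(1-\tfrac{16}9z+z^2-\tfrac29z^4\big)\Big].$$
The remaining pairs contribute nothing. The total is $z^2\Psi(z)$, where
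$$\Psi(z)=\tfrac{73}{64}+\tfrac34z-\tfrac{55}{64}z^2+\tfrac9{32}z^4.$$
Finally, we have the exact identity
$$\begin{aligned}1600\,(1.32-\Psi(z))&=287-1200z+1375z^2-450z^4\\&=(z-0.54)^2(981.34-486z-450z^2)+1.5648z+0.841256,\end{aligned}$$
and the last expression is positive on $[0,1]$. □

The next proof reweights each distribution by its hazard rate, so that the items behave like a single Poisson process. Changes of measure of this kind are common in work on prophet inequalities.

**Lemma 6** *For any mixed vector of $\nu$-reserves with $x=\chi(\boldsymbol\tau)>0$, we have $\mathbf E[s^*]\ge x^{0.66}S(\nu)$.*

*Proof:* Assume $S(\nu)>0$. The *outcome* of an active item is the triple $\omega=(s,u,\xi)$. Write $\omega'\succ\omega$ if $\omega'$ ranks higher. Let $P_i$ be the law of item $i$'s outcome, restricted to the event that it is active. Its total mass $a_i$ satisfies $\prod_i(1-a_i)=x$, so $a_i<1$. We proceed in four steps.

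1. *A formula for $\mathbf E[s^*]$.* Define
$$G_i(\omega)=P_i\{\omega':\omega'\succ\omega\},\qquad d\mu_i=\frac{dP_i}{1-G_i},\qquad\mu=\sum_i\mu_i.$$
The labels make ties a null event, so $G_i$ maps $P_i$ to Lebesgue measure on $[0,a_i]$. Hence $\mu_i\{\omega':\omega'\succ\omega\}=-\ln(1-G_i(\omega))$, and $\mu$ has total mass $Q=\ln(1/x)$. With $t(\omega)=\mu\{\omega':\omega'\succ\omega\}$, independence gives
$$\mathbf E[s^*]=\sum_i\int s\prod_{j\ne i}(1-G_j)\,dP_i=\int s\,e^{-t}\,d\mu.$$
Moreover $\tilde S:=\int s\,d\mu\ge\sum_i\int s\,dP_i=S(\nu)$.

2. *A tail bound.* Let $d>0$, and condition $P_i$ on a margin $s=m$ of positive mass. Since $S_i(\nu)=m\,q_i(\nu+m)$, Fact 1 gives
$$\Pr[u\ge d\mid s=m]\le\frac{m}{(1-\eta)m+d}.\tag{2}$$
The density $1/(1-G_i)$ is no larger at any point with $u\ge d$ than at any point with $u<d$. So (2) also holds under $\mu_i$. By averaging over $i$, it holds under $\mu$.

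3. *The loser of a pair.* Draw two independent outcomes from $\mu/Q$, and let $Z$ be the margin of the lower-ranked one. By symmetry, $\int s\,t\,d\mu=Q^2\,\mathbf E[Z]/2$.

   Suppose the two margins are $m<M$. The outcome with margin $M$ has utility at least $\eta M$, so it loses only if the other also has utility at least $\eta M$. By (2), the conditional expectation of $Z$ is at most $\ell(m,M)$. The same is trivially true when $m=M$. Lemma 5 now gives $\mathbf E[Z]\le1.32\,\tilde S/Q$, and so $\int s\,t\,d\mu\le0.66\,Q\tilde S$.

4. *Convexity.* Jensen's inequality for the probability measure $s\,d\mu/\tilde S$ gives
$$\int s\,e^{-t}\,d\mu\ge\tilde S\exp\Big(-\frac1{\tilde S}\int s\,t\,d\mu\Big)\ge S(\nu)\,e^{-0.66Q}=x^{0.66}S(\nu).\qquad\square$$

### 3.3 Choosing the virtual price

We want the probability that no item is active to be $4/9$. As in Section 4 of Chawla et al. (2007), we deal with jumps in this probability by changing one coordinate at a time.

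**Lemma 7** *Either some vector of $0$-reserves has $\chi\ge4/9$, or for some $\nu$ there is a mixed vector of $\nu$-reserves with $\chi=4/9$ that is supported on at most two vectors.*

*Proof:* Let $A$ be the set of $\nu\in[0,H]$ that have a deterministic reserve vector with $\chi\le4/9$. Define $B$ likewise with $\chi\ge4/9$. These sets cover $[0,H]$, and $H\in B$.

Both sets are closed. To see this, let $\nu^k\to\nu$ and let $\boldsymbol\tau^k$ be vectors of $\nu^k$-reserves. Pass to a subsequence along which $\tau_i^k\to\tau_i$ and $q_i(\tau_i^k)\to\bar q_i$. Then $\bar q_i\le q_i(\tau_i)$ and $(\tau_i-\nu)\bar q_i=S_i(\nu)$. So $\boldsymbol\tau$ is a vector of $\nu$-reserves with $\chi(\boldsymbol\tau)\le\lim\chi(\boldsymbol\tau^k)$, and $A$ is closed. If $S_i(\nu)>0$, then $\bar q_i=q_i(\tau_i)$. If $S_i(\nu)=0$, we may replace $\tau_i$ by the $\nu$-reserve $H$. After these replacements $\chi(\boldsymbol\tau)\ge\lim\chi(\boldsymbol\tau^k)$, so $B$ is closed.

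If $0\in B$ we are done. Otherwise, by connectedness, some $\nu$ lies in $A\cap B$. Pass from one of its two witnesses to the other, one coordinate at a time. Two consecutive vectors have values of $\chi$ on either side of $4/9$, and we mix them. □

Lemmas 4, 6 and 7 together yield our main theorem.

**Theorem 8** *There are a virtual price $\nu$ and a deterministic vector $\boldsymbol\tau$ of $\nu$-reserves such that the pricing $p_i=0.95\,\tau_i+0.05\,\nu$ satisfies*
$$\mathcal R^{\mathbf p}\ \ge\ \tfrac59\big(\nu+S(\nu)\big)\ \ge\ \tfrac59\max(\mathcal R^{\mathcal M},\mathrm{OPT}).$$

*Proof:* Take $\nu$ and $\boldsymbol\tau$ from Lemma 7, and let $x=\chi(\boldsymbol\tau)$. In both cases $x\ge4/9$ and $(1-x)\nu=\frac59\nu$. Lemmas 4 and 6 give
$$\mathcal R^{\mathbf p}\ge\tfrac59\,\nu+\tfrac{19}{20}\big(\tfrac49\big)^{0.66}S(\nu).$$
The second coefficient exceeds $5/9$, because $0.66\ln(9/4)<0.5353<0.5364<\ln1.71$. If $\boldsymbol\tau$ is mixed, keep the better of its two realizations. Corollary 3 gives the second inequality. □

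For discrete explicit distributions this pricing can be found in polynomial time. The sale probabilities of the reserves are constant between breakpoints of the $S_i$. It therefore suffices to try $\nu=0$ and each breakpoint, with the smallest and largest reserves as the two witnesses.

## 4 Approximating the optimal lottery menu

A *lottery menu* offers distributions over items, each at a price. It induces an incentive-compatible, individually rational mechanism on all $\mathbf v\ge0$, with allocation probabilities $y_i(\mathbf v)$ that sum to at most 1. Let $v_{(2)}$ be the second-highest value, or 0 if $n=1$.

The next lemma is a relaxation of the benchmark of Chawla et al. (2015) and Cai et al. (2021). We include a direct proof.

**Lemma 9** *For every $\nu\in[0,H]$, every lottery menu earns at most $\mathbf E[\max(\nu,v_{(2)})]+S(\nu)$.*

*Proof:* Let $c_i=\max(\nu,\max_{j\ne i}v_j)$. Incentive compatibility makes $y_i$ non-decreasing in $v_i$. Define
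$$Y_i=\mathbf 1\{v_i>c_i\}\Big((v_i-c_i)\,y_i(\mathbf v)-\int_{c_i}^{v_i}y_i(t,\mathbf v_{-i})\,dt\Big)\ge0.$$
Conditioning on $\mathbf v_{-i}$ and applying Lemma 2 gives $\mathbf E[Y_i]\le S_i(\nu)$.

If no $i$ has $v_i>c_i$, the payment is at most $\max_iv_i\le\max(\nu,v_{(2)})$. If $v_i>c_i$, then $c_i=\max(\nu,v_{(2)})$. The consumer's value for her lottery is then at most $c_i+(v_i-c_i)y_i(\mathbf v)$, and her utility is at least $\int_{c_i}^{v_i}y_i(t,\mathbf v_{-i})\,dt$. So she pays at most $c_i+Y_i$. □

Jin and Lu (2024) showed that the adversarial-order analysis of prices based on ironed virtual values cannot beat 3 against that benchmark. We avoid this barrier by also considering an ordinary uniform price. The integral below is the one that Jin, Lu, Tang and Xiao (2020) used to compare anonymous reserves with anonymous pricing.

**Theorem 10** *Let $T$ be the supremum of the revenues of uniform prices and of undiscounted uniform virtual prices. Every lottery menu earns at most $(1+\pi^2/6)\,T$.*

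*Proof:* Let $\nu\in(T,H]$, let $\boldsymbol\tau$ be a vector of $\nu$-reserves, and put $x=\chi(\boldsymbol\tau)$. Every price is at least $\nu$, and item $i$ is the only acceptable item with probability at least $x\,q_i(\tau_i)$. So $T\ge(1-x)\nu+xS(\nu)$. This forces $x>0$ and $S(\nu)\le T$. By continuity, $S(T)\le T$.

For $t>T$, the uniform price $t$ shows that $x_t:=\Pr[\max_iv_i<t]\ge1-T/t$. Since $q/(1-q)\ge-\ln(1-q)$,
$$\Pr[v_{(2)}\ge t]=1-x_t-x_t\sum_i\frac{q_i(t)}{1-q_i(t)}\le1-x_t+x_t\ln x_t.$$
The right side decreases in $x_t$. Substituting $1-T/t$ and expanding bounds it by $\sum_{k\ge2}\frac{(T/t)^k}{k(k-1)}$. Integrating over $t>T$ gives
$$\mathbf E[\max(T,v_{(2)})]\le T+T\sum_{k\ge2}\frac1{k(k-1)^2}=\frac{\pi^2}6\,T.$$
Now apply Lemma 9 with $\nu=T$. □

## 5 An efficient approximation scheme

We now work in the discrete explicit model. Compute $\min_\nu(\nu+S(\nu))$. If it is zero there is nothing to do; otherwise rescale the values to make it 1. Corollary 3 and Theorem 8 give $5/9\le\mathrm{OPT}\le1$. Considering uniform prices, we get
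$$\Pr[\max_iv_i\ge t]\le1/t\qquad\text{for all }t>0.\tag{3}$$
Let $1/\epsilon\ge2$ be an integer, and put $\gamma=\epsilon^2$, $K=\epsilon^{-2}$ and $L=\epsilon^{-3}$.

### 5.1 From pricings to plans

Our first step leaves a number of prices and values that depends only on $\epsilon$. Related discretizations, with separate treatment of very high values, appear in Cai and Daskalakis (2015) and Kothari et al. (2019). The rounding lemma is an additive form of a lemma of Nisan (see Chawla et al., 2007, Lemma 36).

**Lemma 11** *Fix the set of items on offer. Suppose $|v_i'-v_i|\le\gamma$ and $|p_i'-(1-\epsilon)p_i|\le\gamma$ for all of them. Then the payment under $(\mathbf p',\mathbf v')$ is at least $1-\epsilon$ times the payment under $(\mathbf p,\mathbf v)$, minus $5\epsilon$.*

*Proof:* Treat buying nothing as an item of value and price zero. Let $i$ be chosen under $(\mathbf p,\mathbf v)$ and $j$ under $(\mathbf p',\mathbf v')$. Then
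$$v_i-p_i\ge v_j-p_j,\qquad v_j-(1-\epsilon)p_j\ge v_i-(1-\epsilon)p_i-4\gamma.$$
Adding these gives $p_j\ge p_i-4\epsilon$. Hence $p_j'\ge(1-\epsilon)p_i-5\epsilon$. □

Let $\hat v_i=\min(L,\gamma\lfloor v_i/\gamma\rfloor)$. Let $h_i=\max_{\tau\ge K}\tau q_i(\tau)$, attained at $\tau_i\ge K$.

**Definition 4 (Plans)** *A* plan *$\mathbf c$ declares each item either* high*, or* low *with a price $c_i\in\{0,\gamma,\dots,K\}$. Let $\hat{\mathcal R}(\mathbf c)$ be the revenue when only the low items are offered, at these prices, to a consumer with values $\hat{\mathbf v}$. The* score *of the plan is*
$$\Phi(\mathbf c)=\hat{\mathcal R}(\mathbf c)+\sum_{i\text{ high}}h_i.$$

**Lemma 12** *Some plan has score at least $(1-\epsilon)\mathrm{OPT}-6\epsilon$. Conversely, for any plan $\mathbf c$, pricing the low items at $(1-\epsilon)c_i$ and the high items at $(1-\epsilon)\tau_i$ earns at least $(1-\epsilon)^2\Phi(\mathbf c)-6\epsilon$.*

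*Proof:* By (3), we have $|\hat v_i-v_i|\le\gamma$ for all $i$ except with probability at most $1/L$. When all prices are at most $K$, the exceptional event accounts for at most $K/L=\epsilon$ of the revenue. So, in expectation, Lemma 11 lets us pass in either direction between $\mathbf v$ and $\hat{\mathbf v}$ with additive loss $6\epsilon$.

Given a pricing $\mathbf p$, declare $i$ high if $p_i\ge K$, and otherwise put $c_i=\gamma\lfloor(1-\epsilon)p_i/\gamma\rfloor$. Under $\mathbf p$, a high item earns at most $h_i$, and the low items earn at most what they would earn if offered alone. Hence $\Phi(\mathbf c)\ge(1-\epsilon)\mathcal R^{\mathbf p}-6\epsilon$.

For the converse, the low items offered alone would earn at least $(1-\epsilon)\hat{\mathcal R}(\mathbf c)-6\epsilon$. By (3), no high item is acceptable with probability at least $1-\epsilon^2/(1-\epsilon)\ge1-\epsilon$. This event is independent of the values of the low items, so they keep a $1-\epsilon$ fraction of that revenue.

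A high item with $v_i\ge\tau_i$ gives utility at least $\epsilon K=1/\epsilon$. It is bought if all other values are below $1/\epsilon$. This has probability at least $1-\epsilon$, independently of $v_i$. So the item earns at least $(1-\epsilon)^2h_i$. □

### 5.2 The algorithm

List the pairs (utility, price) in $\{0,\gamma,\dots,L\}\times\{0,\gamma,\dots,K\}$ in decreasing lexicographic order. There are $D=O(\epsilon^{-9})$ of them. Let $\pi_k$ be the price in the $k$th pair.

For a plan on a set $I$ of items, let $g_k(I)$ be the probability that $(\hat v_i-c_i,c_i)$ is among the first $k$ pairs for some low item $i\in I$. With $g_0=0$,
$$\hat{\mathcal R}(\mathbf c)=\sum_{k=1}^D\pi_k\big(g_k([n])-g_{k-1}([n])\big).\tag{4}$$
For disjoint sets, $g_k(I\cup I')=g_k(I)\oplus g_k(I')$, where $y\oplus y'=y+y'-yy'$.

A dynamic program that adds items one at a time needs precision of order $1/n$, and so has $n^{\Omega(D)}$ states. Instead we merge along a balanced tree, a device familiar from approximate knapsack algorithms. Relative precision of order $1/\log n$ is then enough.

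Fix a balanced binary tree whose leaves are the items. It has $d=\lceil\log_2n\rceil+1$ levels. Put $\delta=\epsilon/(KD)$. To *round* a number in $[0,1]$, replace it by 0 if it is below $\delta/4n$, and otherwise truncate it to $\lceil\log_2(2d/\delta)\rceil+1$ significant bits.

A plan's *signature* at leaf $i$ is the rounded vector $(g_k(\{i\}))_{k\le D}$. At an internal node it is the rounded coordinatewise $\oplus$ of the signatures at the two children. Let $\tilde\Phi(\mathbf c)$ be the score computed with the root signature in place of $g([n])$ in (4).

**Lemma 13** *Every plan has $|\tilde\Phi(\mathbf c)-\Phi(\mathbf c)|\le\epsilon$.*

*Proof:* Let $\theta=1-\delta/2d$. Rounding sends $y$ into $[\theta y-\delta/4n,\ y]$. The operation $\oplus$ is monotone and 1-Lipschitz in each argument, and $(\alpha y)\oplus(\alpha y')\ge\alpha(y\oplus y')$ for $\alpha\in[0,1]$.

By induction, if a subtree has $j$ levels and $N$ nodes, the $k$th coordinate of its signature lies in $[\theta^jg_k-N\delta/4n,\ g_k]$. At the root this interval is contained in $[g_k-\delta,\ g_k]$. So (4) changes by at most $KD\delta=\epsilon$. □

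**Definition 5 (Tree Pricing Algorithm)**

1. *At each node, and for each attainable signature, store a plan for the items below that node that has this signature and maximizes $\sum_{i\text{ high}}h_i$. At a leaf, try every choice. At an internal node, try every pair of entries stored at its children.*
2. *At the root, select the stored plan with the largest $\tilde\Phi$.*
3. *Output the pricing that Lemma 12 associates with this plan.*

**Theorem 14** *The tree pricing algorithm earns at least $(1-29\epsilon)\mathrm{OPT}$. It is deterministic, and runs in time $2^{O(\epsilon^{-9}\log(1/\epsilon))}$ times a fixed polynomial in the input size.*

*Proof:* A node's signature depends only on its children's signatures, and the sum of the $h_i$ is additive. So the algorithm maximizes $\tilde\Phi$ over all plans. By Lemmas 12 and 13 its revenue is at least
$$(1-\epsilon)^2\big((1-\epsilon)\mathrm{OPT}-8\epsilon\big)-6\epsilon\ \ge\ (1-3\epsilon)\mathrm{OPT}-14\epsilon.$$
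Since $\mathrm{OPT}\ge5/9$, this is at least $(1-29\epsilon)\mathrm{OPT}$.

A rounded number takes $O((d/\delta)\log(n/\delta))$ values. Hence each node examines $(\epsilon^{-1}\log2n)^{O(D)}$ pairs of entries. Because $(\ln y)^k\le k!\,y$ for $y\ge1$, this is at most $2^{O(D\log(1/\epsilon))}\,n$. □

## 6 There is no fully polynomial scheme

We reduce from Max-Cut. Every item will have two sensible prices and will rarely be acceptable. The revenue is then governed by interactions between pairs of items, and we use these to encode a graph.

Take a simple graph with $n$ vertices and at least one edge. Replace each edge by two opposite arcs, and number the arcs $e=1,\dots,M$. Put
$$a=10M,\quad b=3a,\quad\theta=\frac1{300n^3M^2},\quad\rho=\frac\theta{2M},\quad\zeta=3(n-1)\theta^2.$$
Let $\alpha_{ie}=4e-2$ if $i$ is the tail of $e$, and $\alpha_{ie}=4e$ otherwise. Let $\beta_{ie}=4e-1$ if $i$ is the head of $e$, and $\beta_{ie}=4e-3$ otherwise. Then $\beta_{je'}>\alpha_{ie}$ exactly when $e'>e$, or when $e'=e$ is the arc from $i$ to $j$. The two are never equal.

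Vertex $i$ becomes an item with the following distribution. Masses at the same value are added.

| Value | Probability |
|---|---|
| $a$ | $(11M+1)\rho/4+\zeta$ |
| $a+\alpha_{ie}$, for each $e$ | $\rho$ |
| $a+4M$ | $(M-1)\rho/4$ |
| $b$ | $M\rho$ |
| $b+\beta_{ie}$, for each $e$ | $\rho$ |
| $0$ | the remainder |

Thus $q_i(a)=3\theta+\zeta\le4\theta$ and $q_i(b)=\theta$. For a vertex set $U$, let $\mathbf p(U)$ price the items of $U$ at $a$ and the others at $b$. Let $C=3an\theta-\frac32an(n-1)\theta^2$.

**Lemma 15** *For every $U$, $\ \big|\mathcal R^{\mathbf p(U)}-C-2a\rho^2\,\mathrm{cut}(U)\big|\le a\rho^2/2$.*

*Proof:* Rank the acceptable items by utility, then price, then index. Let $N_i$ be the number ranked above $i$. The payment is
$$\sum_ip_i\mathbf 1\{N_i=0\}=\sum_ip_i-\sum_ip_iN_i+\sum_ip_i(N_i-1)^+,\tag{5}$$
where the sums run over acceptable items.

The first sum on the right has expectation $3an\theta+a\zeta|U|$. The third is at most $b$ times the number of acceptable triples, so its expectation lies in $[0,32an^3\theta^3]$.

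The second sum charges each acceptable pair the price of its lower-ranked member. Outcomes that use the extra mass $\zeta$ contribute between 0 and $b\binom n2\cdot2\zeta\cdot4\theta\le36an^3\theta^3$ in total. We compute the rest with that mass removed.

A pair inside $U$ is charged $9a\theta^2$ in expectation, and a pair outside $U$ is charged $3a\theta^2$. Now let $i\in U$ and $j\notin U$. Both are acceptable with probability $3\theta^2$. In that event $j$ ranks higher exactly when $v_i=a$, or when $v_i=a+\alpha_{ie}$ and $v_j=b+\beta_{je'}$ with $\beta_{je'}>\alpha_{ie}$. These cases have total probability
$$\tfrac{11M+1}4\rho\cdot2M\rho+\tbinom M2\rho^2+\rho^2\mathbf 1\{ij\text{ is an edge}\}=\tfrac32\theta^2+\rho^2\mathbf 1\{ij\text{ is an edge}\}.$$
The charge is $a$ in these cases and $3a$ otherwise. Its expectation is therefore $6a\theta^2-2a\rho^2\mathbf 1\{ij\text{ is an edge}\}$.

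Since 6 is the average of 9 and 3, the charges add up to
$$(n-1)\big(\tfrac32n+3|U|\big)a\theta^2-2a\rho^2\,\mathrm{cut}(U).$$
By the choice of $\zeta$, the terms in $|U|$ cancel in (5). The two error terms have opposite signs, and $36an^3\theta^3=0.48\,a\rho^2$. □

**Lemma 16** *Rounding all prices up to integers does not decrease revenue. An integer pricing with some price outside $\{a,b\}$ earns at most $C-a\rho^2$.*

*Proof:* The first claim was observed by Chen et al. (2014). Values are integers, so the item originally bought still has the greatest utility after rounding, and that utility is nonnegative. Ties go to the most expensive item, so the payment does not fall.

For the second claim, both $aq_i(a)$ and $bq_i(b)$ are at most $3a\theta+a\zeta$. For any other integer $p$, the product $p\,q_i(p)$ is at most

- $(a-1)(3\theta+\zeta)$ if $p<a$;
- $14M\cdot2\theta$ if $a<p\le a+4M$;
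- $(b-1)\theta$ if $a+4M<p<b$;
- $34M\cdot\theta/2$ if $p>b$.

Each of these is at most $3a\theta+a\zeta-\theta$. Hence
$$\mathcal R^{\mathbf p}\le\sum_ip_iq_i(p_i)\le C+\tfrac92an^2\theta^2-\theta\le C-\theta/2\le C-a\rho^2.\qquad\square$$

**Theorem 17** *BUPP is strongly NP-hard. Unless P = NP, no algorithm computes a $(1-\epsilon)$-approximation in time polynomial in the input size and $1/\epsilon$. The same holds for additive error $\epsilon$ with values in $[0,1]$. Under the Exponential Time Hypothesis, no $(1-\epsilon)$-approximation runs in time $2^{o(\epsilon^{-1/8})}$ times a fixed polynomial.*

*Proof:* The values are polynomially bounded integers, and the probabilities have a polynomially bounded common denominator. By Lemmas 15 and 16, any pricing with revenue greater than $\mathrm{OPT}-a\rho^2$ rounds up to $\mathbf p(U)$ for a maximum cut $U$.

Since $\mathrm{OPT}\le4an\theta$, a $(1-\epsilon)$-approximation with $1/\epsilon=6000n^4M^4$ has this property. Dividing all values by $34M$ gives the additive statement.

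Finally, Max-Cut is NP-hard. Under the Exponential Time Hypothesis it has no $2^{o(n+M)}$-time algorithm, by the sparsification lemma of Impagliazzo, Paturi and Zane (2001) and the standard linear-size reduction from 3-SAT. Here $\epsilon^{-1/8}=O(n+M)$. □

## 7 Conclusions

Under the Exponential Time Hypothesis, Theorems 14 and 17 show that the best dependence on the accuracy is $2^{(1/\epsilon)^{\Theta(1)}}$. Several questions remain.

- What is the worst-case ratio between Myerson's auction and the optimal pricing? We do not claim that $9/5$ is tight. Against the bound $\nu+S(\nu)$, no factor below $e/(e-1)$ is possible, as $n$ items each worth 1 with probability $1/n$ show.
- Can discounts improve Theorem 10? Its proof still lets an adversary choose among the acceptable items.
- What is the right power of $1/\epsilon$ in the exponent of the running time? Our bounds are $1/8$ and, up to a logarithmic factor, 9.
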